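\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}

\begin{document}

\title[Dimension-free sparse domination]{Dimension-free sparse domination of Calder\'on--Zygmund operators.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Calder\'on--Zygmund theorem in $L^p$ and the $A_2$ theorem with constants independent of the dimension, for singular integrals that need not be convolutions. The kernel is Hilbert space valued and satisfies size and smoothness estimates normalised as for the Riesz kernel. Boundedness on $L^2$ is the only other assumption. We dominate the bilinear form of the operator, with an absolute constant, by a sparse form along Brownian trajectories. This gives the bound $Cpp'$ in $L^p$ and a linear bound in the Poisson $A_2$ characteristic. For kernels with only first order estimates, we show that no dimension-free theorem holds.
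\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a singular integral operator, bounded on $L^2(\R^n)$, with kernel $K(x,y)$. We compare $K$ with
\[ k(z)=\frac{1}{|S^{n-1}|\,|z|^n}, \]
which has mass one on every annulus $\{r<|z|<er\}$ and satisfies $|\nabla k|=nk/|z|$ and $\Delta k=2nk/|z|^2$. Accordingly, a radial derivative of $K$ may cost a factor $n/|x-y|$ and a Laplacian a factor $n/|x-y|^2$. We require such estimates for up to two of these operations, and only on average over spheres. Let $\|T\|_{CZ}$ be the sum of the constant in these estimates and the $L^2$ norm of $T$.

We show that $\langle Tf,g\rangle$ is bounded by an absolute multiple of $\|T\|_{CZ}$ times a sparse form. This form is built from the Poisson extensions of $|f|$ and $|g|$, sampled at stopping times of Brownian motion in the upper half-space. It follows that
\[ \|Tf\|_{L^p}\leqslant Cpp'\,\|T\|_{CZ}\|f\|_{L^p},\qquad
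\|Tf\|_{L^2(w)}\leqslant C\,\|T\|_{CZ}\,Q_2(w)\,\|f\|_{L^2(w)}, \]
where $Q_2(w)$ is the Poisson $A_2$ characteristic and $C$ is an absolute constant.

\medskip

In a fixed dimension, the first inequality goes back to Calder\'on and Zygmund \cite{CZ}. The second, with the classical characteristic, is Hyt\"onen's $A_2$ theorem \cite{Hy}, later proved by sparse domination in \cite{Le,La}. The constants in these proofs depend on $n$ through doubling, covering lemmas or the number of dyadic grids.

Dimension-free estimates began with Stein's theorem on the Riesz vector \cite{St83}. They have been obtained from special structure of the operator, for instance by the method of rotations \cite{DR}, by the martingale representation of Gundy and Varopoulos \cite{GV}, or by bilinear embeddings \cite{DV}. The dimension-free linear $A_2$ bound for the Riesz vector is due to Domelevo, Petermichl and Wittwer \cite{DPW}. Domelevo and Petermichl \cite{DP} then developed sparse domination for martingales in continuous time, and with \v{S}kreb \cite{DPS} they applied it to the Bakry--Riesz vector. In those works the operator is first written as the projection of a stochastic integral.

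At the endpoint, Janakiraman \cite{Ja} obtained a weak type $(1,1)$ constant of order $\log n$ for a class of convolution kernels; see also \cite{SS}. Ouyang, Spector and Stockdale \cite{OSS} recently removed the logarithm for the Riesz vector. In another direction, \cite{JMPX} develops a Calder\'on--Zygmund theory for Markov semigroups. To our knowledge, a dimension-free bound for general kernels, deduced from $L^2$ boundedness alone, is new even without weights.

\medskip

Let us describe the argument. The classical proofs test $T$ on a ball and estimate what lies outside a dilate of that ball. We never test on a single ball. Instead we cut the half-space according to the sizes of the two Poisson extensions. On each piece we replace them by harmonic extensions of new functions, whose $L^2$ norms are controlled by a martingale energy. The $L^2$ bound of $T$ is applied to these functions on the whole of $\R^n$. The errors are commutators, and the Gaussian logarithmic Sobolev inequality bounds them by the same energy. The last step, from the energy to weighted estimates, uses the sparse operators of \cite{DP}.

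Our hypotheses involve more derivatives than those of the theory in a fixed dimension. Theorem~\ref{thm:ex} shows that some additional smoothness is necessary; we do not determine the minimal amount. As in \cite{DPW}, the weights belong to the Poisson class, which is smaller than the classical one when $n>1$.

\section{Definitions and Main Results}

Let $\cH$ be a real separable Hilbert space. Scalar functions are real valued. We write $A\lesssim B$ if $A\leqslant CB$ with an absolute constant $C$.

\begin{definition}
For an $\cH$ valued kernel $N(x,y)$, let $[N]$ be the infimum of all $\lambda>0$ such that, for all $x\in\R^n$, $r>0$ and unit vectors $\xi\in\cH$, the average of
\[ \exp\Big(\frac{|\langle N(x,y),\xi\rangle|}{\lambda\,k(x-y)}\Big) \]
over the sphere $\{y:|y-x|=r\}$ is at most $2$.
\end{definition}

In particular $|N|\leqslant k$ implies $[N]\lesssim1$. Put
\[ \cD_x=\frac{(x-y)\cdot\nabla_x}{n},\qquad \cL_x=\frac{|x-y|^2\Delta_x}{n}, \]
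and define $\cD_y,\cL_y$ by exchanging $x$ and $y$.

\begin{definition}
Let $T:L^2(\R^n)\to L^2(\R^n;\cH)$ be bounded. Suppose that there is a kernel $K$, of class $C^4$ off the diagonal, such that
\[ \langle Tf,g\rangle=\iint\langle K(x,y),g(x)\rangle f(y)\,dy\,dx \]
for bounded $f,g$ with disjoint compact supports. We set
\[ \|T\|_{CZ}=\|T\|_{L^2\to L^2}+\max_{i+j\leqslant2}\big([\cD_x^i\cL_x^jK]+[\cD_y^i\cL_y^jK]\big). \]
\end{definition}

This is finite whenever $K$ satisfies the classical estimates $|\partial^\alpha K|\leqslant C|x-y|^{-n-|\alpha|}$ for $|\alpha|\leqslant4$. Here are examples in which the kernel constants are also uniform in $n$. Write $\theta=(x-y)/|x-y|$.

The kernel of the Riesz vector is $c_n\theta k$ with $c_n\lesssim\sqrt n$. The kernel of $\nabla^2\Delta^{-1}$ is $(I-n\theta\otimes\theta)k$, with values in the Hilbert--Schmidt matrices. Both are eigenfunctions of $\cD$ and $\cL$ with bounded eigenvalues, so concentration on the sphere gives $\|T\|_{CZ}\lesssim1$. For kernels that are not convolutions, take
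\[ K(x,y)=k(x-y)\sum_j A_j(\omega_j\cdot x)\,\eta\Big(\frac{|x-y|}{2^j\sqrt n}\Big), \]
with a fixed $\eta\in C_c^\infty(\frac12,2)$, unit vectors $\omega_j$, and $|A_j^{(m)}|\leqslant2^{-jm}$ for $0\leqslant m\leqslant4$. The required derivatives of the $j$-th term are bounded by $C(1+n(\omega_j\cdot\theta)^2)k$.

\medskip

Let $P_t$ be the Poisson semigroup, with kernel $p_t$. Let $W$ be Brownian motion in $\R^{n+1}_+$, stopped at the time $\tau_\partial$ when it reaches the boundary. We write $\E_{x,R}$ when it starts at $(x,R)$, and $\E_R=\int_{\R^n}\E_{x,R}\,dx$. Under $\E_R$ the exit point $W_\infty$ is distributed as Lebesgue measure. The next notions come from \cite{DP}.

\begin{definition}
An increasing sequence of stopping times $\tau_j$, with $E_j=\{\tau_j<\infty\}$, is sparse if $\PP(E_{j+1}\,|\,\mathcal F_{\tau_j})\leqslant\frac12$ on $E_j$. Its sparse operator is
\[ \cS(X)=\sum_{j\geqslant0}\E\big[|X|\,\big|\,\mathcal F_{\tau_j}\big]1_{E_j}. \]
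\end{definition}

\begin{definition}
For $1<p<\infty$, a weight $w$ on $\R^n$ and $\sigma=w^{-1/(p-1)}$, the Poisson $A_p$ characteristic is
\[ Q_p(w)=\sup_{x,t}P_tw(x)\,(P_t\sigma(x))^{p-1}. \]
\end{definition}

We can now state the results.

\begin{theorem}\label{thm:sparse}
Let $f:\R^n\to\R$ and $g:\R^n\to\cH$ be bounded with compact support. There is a sparse sequence of stopping times, depending only on $|f|$ and $|g|$, such that for every $T$
\[ |\langle Tf,g\rangle|\lesssim\|T\|_{CZ}\,\liminf_{R\to\infty}\E_R\big[\cS(f(W_\infty))\,|g(W_\infty)|\big]. \]
\end{theorem}

\begin{theorem}\label{thm:weights}
For $1<p<\infty$ we have
\begin{align*}
\|Tf\|_{L^p}&\lesssim pp'\,\|T\|_{CZ}\|f\|_{L^p},\\
\|Tf\|_{L^p(w)}&\leqslant C_p\,\|T\|_{CZ}\,Q_p(w)^{\max\{1,\frac1{p-1}\}}\|f\|_{L^p(w)},
\end{align*}
where $C_p$ depends only on $p$.
\end{theorem}

The growth in $p$ in the first estimate, and the power of $Q_2(w)$ in the second, are optimal already for the Hilbert transform; for the latter see \cite{PW}. The conditions on the Laplacians cannot be dropped.

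\begin{theorem}\label{thm:ex}
For all large $n$ there is a scalar operator $T$ on $\R^n$ with
\[ \|T\|_{L^2\to L^2}\lesssim1,\qquad |K|\lesssim k,\qquad |\nabla_xK|+|\nabla_yK|\lesssim\frac{nk}{|x-y|}, \]
such that $\|T\|_{L^p\to L^p}\gtrsim(\log n)^{1-2/p}$ for all $2<p<\infty$.
\end{theorem}

The main work goes into the following estimate. For nonzero $f\geqslant0$ and $g$, bounded with compact support, put
\[ F=P_tf,\qquad G=P_t|g|,\qquad v=P_tg,\qquad
\fe=\frac GF|\nabla F|^2+\frac FG\big(|\nabla G|^2+|\nabla v|^2\big), \]
where the gradients are taken in $(x,t)$.

\begin{proposition}\label{prop}
With this notation,
\[ |\langle Tf,g\rangle|\lesssim\|T\|_{CZ}\Big(\int f|g|\,dx+\int_0^\infty\!\!\int \fe(x,t)\,t\,dx\,dt\Big). \]
\end{proposition}

From now on, except in the last section, $\|T\|_{CZ}=1$.

\section{Sparse Domination}

In this section we deduce Theorem~\ref{thm:sparse} from Proposition~\ref{prop}. Suppose first that $f\geqslant0$. Write $F_s=F(W_s)$, and likewise $G_s$ and $v_s$. These are bounded continuous martingales.

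\subsection{Stopping procedure}
Let $\tau_0=0$, and on $E_j$ let
\[ \tau_{j+1}=\inf\{s\in(\tau_j,\tau_\partial):F_s\geqslant4F_{\tau_j}\text{ or }G_s\geqslant4G_{\tau_j}\}. \]

\subsection{Sparseness}
By Doob's weak type inequality, each of the two thresholds is reached with conditional probability at most $\frac14$. So the sequence is sparse, and almost surely only finitely many $\tau_j$ are finite. Let $\Sigma=\sum_jF_{\tau_j}G_{\tau_j}1_{E_j}$. Then
\[ \E_R\Sigma=\E_R\big[\cS(f(W_\infty))|g(W_\infty)|\big]. \]
The stopping rule, and the disjointness of the sets $E_j\setminus E_{j+1}$, give
\begin{equation}\label{eq:max}
\sup_sF_sG_s\leqslant16\,\Sigma,\qquad \E_R\Sigma\leqslant2\,\E_R\sup_sF_sG_s.
\end{equation}

\subsection{Domination}
Between $\tau_j$ and $\tau_{j+1}\wedge\tau_\partial$ we have $F\leqslant4F_{\tau_j}$ and $|v|\leqslant G\leqslant4G_{\tau_j}$. On this interval apply It\^o's formula to $F\log(F/F_{\tau_j})$, $G\log(G/G_{\tau_j})$ and $|v|^2/G$. Their Laplacians are
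\[ \frac{|\nabla F|^2}F,\qquad\frac{|\nabla G|^2}G,\qquad\frac2G\Big|\nabla v-\frac vG\otimes\nabla G\Big|^2. \]
The conditional expectations of the time integrals of these Laplacians are therefore $\lesssim F_{\tau_j}$, $G_{\tau_j}$ and $G_{\tau_j}$ respectively. Hence
\[ \E\Big[\int_{\tau_j}^{\tau_{j+1}\wedge\tau_\partial}\fe(W_s)\,ds\,\Big|\,\mathcal F_{\tau_j}\Big]\lesssim F_{\tau_j}G_{\tau_j}. \]
Under $\E_R$ the occupation density of $W$ is $2\min(t,R)$. Summing over $j$ and using \eqref{eq:max}, we get
\[ \int f|g|+\iint\fe\,\min(t,R)\,dx\,dt\lesssim\E_R\sup_sF_sG_s. \]
Let $R\to\infty$ and apply Proposition~\ref{prop}. For general $f$, do this for $f_+$ and $f_-$. We obtain
\begin{equation}\label{eq:dom}
|\langle Tf,g\rangle|\lesssim\liminf_{R\to\infty}\E_R\sup_sF_sG_s,\qquad F=P_t|f|.
\end{equation}
The first inequality of \eqref{eq:max}, for the pair $|f|,|g|$, completes the proof.

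\section{Weighted Estimates}

We prove Theorem~\ref{thm:weights}. The unweighted estimate follows from \eqref{eq:dom} by the inequalities of H\"older and Doob.

For the weighted estimate we use the theorem on sparse operators of \cite{DP}. It states that on any filtered probability space, if $w_\tau\sigma_\tau^{p-1}\leqslant Q$ for all stopping times $\tau$, then
\[ \|\cS(X)\|_{L^p(w)}\leqslant c_pQ^{\max\{1,\frac1{p-1}\}}\|X\|_{L^p(w)}. \]
Under $\E_{x,R}$, the weight $w(W_\infty)$ satisfies the hypothesis with $Q=Q_p(w)$. Thus $\E_{x,R}[\cS(f(W_\infty))|g(W_\infty)|]$ is at most
\[ c_pQ_p(w)^{\max\{1,\frac1{p-1}\}}\,P_R(|f|^pw)(x)^{1/p}\,P_R(|g|^{p'}\sigma)(x)^{1/p'}. \]
Integrate in $x$, and conclude by H\"older's inequality, Theorem~\ref{thm:sparse} and duality.

Other bounds for these sparse operators, such as the two weight estimates of \cite{GL}, transfer to $T$ in the same way.

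\section{Decomposition of the Operator}

In this section we write $T$ as a sum of operators acting on Poisson extensions at dyadic heights.

\subsection{Kernels at one scale}
Let $\gamma_s$ be the centred Gaussian density with covariance $sI$. We have
\[ p_t=\int_0^\infty\gamma_s\,\mu_t(ds),\qquad\mu_t(ds)=t(2\pi)^{-1/2}s^{-3/2}e^{-t^2/2s}\,ds. \]
Hence
\begin{equation}\label{eq:harnack}
p_{t'}\leqslant\frac{t'}t\,p_t\qquad(t\leqslant t').
\end{equation}
Since $\int\partial_tp_t=0$, this gives $\|\partial_tp_t\|_1\leqslant2/t$. By the semigroup property,
\begin{equation}\label{eq:analytic}
\|\partial_t^4p_t\|_1\lesssim t^{-4}.
\end{equation}
If $\chi_n^2$ is a chi-square variable with $n$ degrees of freedom, the substitution $s=|z|^2/u$ shows that
\begin{equation}\label{eq:chi}
\int_I\gamma_s(z)\,\frac{ds}s=2k(z)\,\PP\big(|z|^2/\chi_n^2\in I\big).
\end{equation}

For a kernel $N$ and $\varphi\geqslant0$, write
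\[ |N|\varphi(x)=\sup_{|\xi|=1}\int|\langle N(x,y),\xi\rangle|\varphi(y)\,dy. \]
We call $N$ \emph{regular at scale $t$} if, for all $\varphi\geqslant0$,
\begin{align}
|N|\varphi&\lesssim(P_{2t}\varphi^{4/3})^{3/4},\label{eq:R1}\\
|N|(\varphi^2)&\lesssim P_{2t}(\varphi^2+t^2|\nabla\varphi|^2),\label{eq:R2}
\end{align}
where $\varphi\in H^1_{\rm loc}$ in the second line. By \eqref{eq:R1}, such an operator has norm $\lesssim1$ on $L^2$ and on $L^\infty$. We will often use the following consequence of the Cauchy--Schwarz inequality: for a probability measure $\lambda$,
\begin{equation}\label{eq:fisher}
\big|\nabla(\lambda*\varphi^2)^{1/2}\big|^2\leqslant\lambda*|\nabla\varphi|^2.
\end{equation}

\begin{lemma}\label{lem:reg}
If $[N]\lesssim1$ and $N$ is supported where $\frac12\sqrt n\,t\leqslant|x-y|\leqslant2\sqrt n\,t$, then $N$ is regular at scale $t$.
\end{lemma}

\begin{proof}
We may assume $[N]<1$. The inequalities of Chernoff and Markov give $\PP(n/16\leqslant\chi_n^2\leqslant16n)\geqslant\frac12$. By \eqref{eq:chi}, on the support of $N$,
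\[ k\leqslant\Gamma:=\int_{t^2/64}^{64t^2}\gamma_s\,\frac{ds}s. \]
Also $\Gamma\lesssim p_{2t}$ everywhere, by the formula for $\mu_{2t}$.

Fix $x$ and $\xi$, and put $\kappa(y)=|\langle N(x,y),\xi\rangle|/k(x-y)$. Then $\int e^\kappa\,d\gamma_s\leqslant2$ for every Gaussian measure $\gamma_s$ centred at $x$. H\"older's inequality gives \eqref{eq:R1}. The variational formula for entropy and Gross's logarithmic Sobolev inequality \cite{Gr} give
\[ \int\kappa\varphi^2d\gamma_s\leqslant\operatorname{Ent}_{\gamma_s}(\varphi^2)+\log2\int\varphi^2d\gamma_s\leqslant\int(2s|\nabla\varphi|^2+\varphi^2)\,d\gamma_s. \]
Integrating in $s$ proves \eqref{eq:R2}.
\end{proof}

\subsection{Truncations}
Fix $\vartheta\in[1,2]$ and put $t_j=\vartheta2^j$ for $j\in\mathbb Z$. Choose $\eta\in C_c^\infty(\frac12,2)$ with $\eta\geqslant0$ and $\sum_l\eta(2^{-l}u)=1$ for $u>0$. Let $T_l$ be the operator with kernel
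\[ K_l=\eta\Big(\frac{|x-y|}{\sqrt n\,t_l}\Big)K. \]

Let $r=|x-y|$. In either variable, $\cD$ and $\cL$ commute, and for a function $\zeta(r)$ we have
\begin{align*}
\cD(\zeta K)&=\zeta\,\cD K+n^{-1}r\zeta'K,\\
\cL(\zeta K)&=\zeta\,\cL K+2r\zeta'\,\cD K+n^{-1}\big(r^2\zeta''+(n-1)r\zeta'\big)K,\\
n^{-2}r^4\Delta^2&=\cL^2-4\cD\cL+(8/n-2)\cL.
\end{align*}
By these identities and Lemma~\ref{lem:reg}, the three kernels
\begin{equation}\label{eq:three}
K_l,\qquad t_l^4\Delta_x^2K_l,\qquad t_l^4\Delta_y^2K_l
\end{equation}
are regular at scale $t_l$.

The next lemma truncates by Schur multipliers, an idea used for singular integrals by Liaw and Treil \cite{LT}.

\begin{lemma}\label{lem:trunc}
The sums $\sum_{l_0\leqslant l\leqslant l_1}T_l$ have norm $\lesssim1$ on $L^2$. Moreover $T$ is a weak limit of such sums plus multiplication by a function of size $\lesssim1$.
\end{lemma}

\begin{proof}
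A bounded operator whose kernel vanishes off the diagonal commutes with indicator functions, so it is a multiplication. The second assertion therefore follows from the first by weak compactness.

Let $\phi_t(z)=e^{-|z|^2/(nt^2)}=\E e^{i\zeta\cdot z}$, where $\zeta$ is a Gaussian vector. Put $T^{(t)}=\E[e^{i\zeta\cdot x}Te^{-i\zeta\cdot y}]$. This operator has norm at most $1$ and kernel $K\phi_t$. For $t<t'$, let $I_{t,t'}$ be the sum over $l$ of the operators with kernels $K_l(\phi_{t'}-\phi_t)$. By Lemma~\ref{lem:reg}, the sum converges in norm and $\|I_{t,t'}\|\lesssim\log(t'/t)$.

The operator $D=T^{(t')}-T^{(t)}-I_{t,t'}$ is a multiplication, so $D=D^{(s)}$ for all $s>0$. On the other hand,
\[ D^{(s)}=T^{(u')}-T^{(u)}-I_{u,u'},\qquad u^{-2}=t^{-2}+s^{-2},\quad u'^{-2}=t'^{-2}+s^{-2}. \]
As $s\to0$ we have $u'/u\to1$, so the total variation distance between the two Gaussian laws tends to zero. Hence $\|D^{(s)}\|\to0$ and $D=0$. In particular $\|I_{t,t'}\|\leqslant2$.

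Finally, on the support of $K_m$, the function $\sum_{l'\leqslant l}\eta(|x-y|/\sqrt n\,t_{l'})$ differs from $\phi_{t_l}$ by $\lesssim4^{-|m-l|}$. By Lemma~\ref{lem:reg} again, $\sum_{l_0\leqslant l\leqslant l_1}T_l$ differs from $I_{t_{l_0-1},t_{l_1}}$ by an operator of norm $\lesssim1$.
\end{proof}

\subsection{Factorisation}
Put
\[ Q_j=P_{t_j},\qquad q(x)=4-6x+4x^2-x^3,\qquad\Pi_j=Q_jq(Q_j)=I-(I-Q_j)^4. \]
Note that $Q_{j+1}=Q_j^2$.

\begin{lemma}\label{lem:fact}
Let $T'=\sum_{l_0\leqslant l\leqslant J}T_l$ and $j_0\leqslant l_0$. There are operators $S_j$ such that
\[ \Pi_{j_0}T'\Pi_{j_0}=\sum_{j=j_0}^J\cT_j,\qquad\cT_j=Q_jS_jQ_j. \]
Both $S_j$ and $\cT_j$ are regular at scale $t_j$. The partial sums $\cT_{<i}=\sum_{j_0\leqslant j<i}\cT_j$ have norm $\lesssim1$ on $L^2$.
\end{lemma}

\begin{proof}
Set $T_l=0$ outside $[l_0,J]$. Write $q_j=q(Q_j)$ and $\tilde q_j=Q_jq(Q_j^2)$, so that $\Pi_j=Q_jq_j$ and $\Pi_{j+1}=Q_j\tilde q_j$. Define
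\[ S_j=q_jT_jq_j+\sum_{l>j}\big((q_j-\tilde q_j)T_lq_j+\tilde q_jT_l(q_j-\tilde q_j)\big). \]
Then
\[ \cT_j=\Pi_jT_j\Pi_j+\sum_{l>j}(\Pi_jT_l\Pi_j-\Pi_{j+1}T_l\Pi_{j+1}). \]
Telescoping gives
\[ \cT_{<i}=\Pi_{j_0}T'\Pi_{j_0}-\Pi_i\Big(\sum_{l\geqslant i}T_l\Big)\Pi_i. \]
This proves the identity and, by Lemma~\ref{lem:trunc}, the bound on partial sums.

The operator $q_j-\tilde q_j$ is $(I-Q_j)^4$ times a fixed polynomial in $Q_j$. Moreover
\[ (I-Q_j)^4=t_j^4\Delta^2\Big(\frac1{t_j}\int_0^{t_j}P_t\,dt\Big)^4. \]
So the part of $S_j$ or $\cT_j$ with $l=j+m$ is $16^{-m}$ times a signed average, of bounded total mass, of operators $P_{t'}NP_{t''}$. Here $0\leqslant t',t''\lesssim t_j$, and $N$ is one of the kernels \eqref{eq:three}.

By Jensen's inequality and \eqref{eq:fisher}, the operator $P_{t'}NP_{t''}$ satisfies \eqref{eq:R1} and \eqref{eq:R2} with the semigroup at time $2t_l+t'+t''$ and with the factor $t_l^2=4^mt_j^2$. By \eqref{eq:harnack}, $p_{2t_l+t'+t''}\lesssim2^mp_{2t_j}$. Thus both inequalities hold at scale $t_j$ with a loss of at most $8^m$. Since $\sum_m(8/16)^m<\infty$, regularity follows.
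\end{proof}

\section{The Energy Estimate}

In this section we prove Proposition~\ref{prop}. The function $Z=(F,G,v)$ takes values in the convex cone $\{F>0,\ G>0,\ |v|\leqslant G\}$. A subscript $j$ denotes restriction to the height $t_j$, so that $Z_{j+1}=Q_jZ_j$. For two points of the cone put
\[ B(Z,Z')=\frac{G+G'}{F+F'}(F-F')^2+\frac{F+F'}{G+G'}\big((G-G')^2+|v-v'|^2\big). \]
Define the discrete energy
\[ \cE_\vartheta=\sum_{j\in\mathbb Z}\Big(\iint p_{t_j}(x-y)B(Z_{j+1}(x),Z_j(y))\,dx\,dy+t_j^2\int\fe(x,t_j)\,dx\Big). \]
We will prove, in the notation of Lemma~\ref{lem:fact}, that
\begin{equation}\label{eq:goal}
\Big|\sum_{j=j_0}^J\langle S_jF_j,v_j\rangle\Big|\lesssim\int F_{j_0}G_{j_0}+\cE_\vartheta,
\end{equation}
and that
\begin{equation}\label{eq:avg}
\int_1^2\cE_\vartheta\,\frac{d\vartheta}\vartheta\lesssim\iint\fe\,t\,dx\,dt.
\end{equation}
The left side of \eqref{eq:goal} is $|\langle\Pi_{j_0}T'\Pi_{j_0}f,g\rangle|$. Letting $j_0\to-\infty$ and using Lemma~\ref{lem:trunc}, we get $|\langle Tf,g\rangle|\lesssim\int f|g|+\cE_\vartheta$ for every $\vartheta$. The proposition then follows from \eqref{eq:avg}.

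In the proof of \eqref{eq:goal} we shift the indices so that $j_0=0$.

\subsection{Cutting by levels}
Choose $\chi\in C_c^\infty(\frac12,2)$ with $\chi\geqslant0$ and $\sum_{a\in\mathbb Z}\chi(2^{-a}u)^2=1$ for $u>0$. Put
\[ \chi_{ab}=\chi(2^{-a}F)\chi(2^{-b}G),\qquad U^{ab}=2^{-a}\chi_{ab}F,\qquad V^{ab}=2^{-b}\chi_{ab}v. \]
We claim that
\begin{equation}\label{eq:cut}
\sum_j\Big|\langle S_jF_j,v_j\rangle-\sum_{a,b}2^{a+b}\langle S_jU_j^{ab},V_j^{ab}\rangle\Big|\lesssim\cE_\vartheta.
\end{equation}

Work at the height $t_j$. We have
\[ 1-\sum_{a,b}\chi_{ab}(x)\chi_{ab}(y)=\frac12\sum_{a,b}(\chi_{ab}(x)-\chi_{ab}(y))^2\lesssim\rho(Z(x),Z(y))^2, \]
where
\[ \rho(Z,Z')^2=\Big(\frac{F-F'}{F+F'}\Big)^2+\Big(\frac{G-G'}{G+G'}\Big)^2. \]
For fixed $x$, apply \eqref{eq:R2} to $\varphi(y)=F(y)^{1/2}\rho(Z(x),Z(y))$. Differentiation gives
\[ G(x)|\nabla\varphi(y)|^2\lesssim G(x)\frac{|\nabla F(y)|^2}{F(y)}+F(y)\frac{|\nabla G(y)|^2}{G(y)}. \]
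Since $P_{2t_j}G_j\leqslant3G_j$ by \eqref{eq:harnack}, the $j$-th term of \eqref{eq:cut} is
\[ \lesssim t_j^2\int\fe(x,t_j)\,dx+\iint p_{2t_j}(x-y)G_j(x)F_j(y)\rho(Z_j(x),Z_j(y))^2\,dx\,dy. \]
In the double integral write $p_{2t_j}(x-y)=\int p_{t_j}(x-z)p_{t_j}(z-y)\,dz$, and use
\[ \rho(Z_j(x),Z_j(y))\lesssim\rho(Z_j(x),Z_{j+1}(z))+\rho(Z_{j+1}(z),Z_j(y)). \]
In the first resulting term, integration in $y$ turns $F_j(y)$ into $F_{j+1}(z)$. In the second, integration in $x$ turns $G_j(x)$ into $G_{j+1}(z)$. As $(F+F')(G+G')\rho^2\leqslant B$, the claim follows.

\subsection{Sources}
Fix $a,b$ and replace $f,g$ by $2^{-a}f,2^{-b}g$. Thus $U=\chi(F)\chi(G)F$ and $V=\chi(F)\chi(G)v$. Put
\[ \nu_0=U_0,\qquad\nu_j=U_j-Q_{j-1}U_{j-1}\quad(1\leqslant j\leqslant J), \]
and define $\nu_j'$ in the same way from $V$. Then
\begin{equation}\label{eq:duhamel}
U_j=\sum_{i\leqslant j}P_{t_j-t_i}\nu_i,\qquad V_j=\sum_{i\leqslant j}P_{t_j-t_i}\nu_i'.
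\end{equation}

We need a majorant of these sources whose square root has a controlled gradient. Let $\omega(Z)\in[0,1]$ be a fixed smooth function of $(F,G)$, equal to $1$ on $[\frac12,2]^2$ and supported in $[\frac14,4]^2$. With $d=|Z-Z'|$, put
\[ \beta(Z,Z')=\omega(Z)^2\min(d^2,d)+\omega(Z')^2\min(d,\tfrac18)^2. \]
Define $e_0=\omega(Z_0)^2$ and
\[ e_j(x)=\int p_{t_{j-1}}(u)\,\beta(Z_j(x),Z_{j-1}(x-u))\,du\qquad(1\leqslant j\leqslant J). \]
Finally let
\[ D_j=\int e_j+t_j^2\int|\nabla\sqrt{e_j}|^2,\qquad m=m_{ab}=\sum_{j=0}^JD_j. \]

\begin{lemma}\label{lem:source}
We have
\begin{gather}
|\nu_j|+|\nu_j'|\lesssim e_j,\label{eq:s1}\\
\sum_{i\leqslant j}P_{t_j-t_i}e_i\lesssim1,\label{eq:s2}\\
\sum_{a,b}2^{a+b}m_{ab}\lesssim\int F_0G_0+\cE_\vartheta.\label{eq:s3}
\end{gather}
In the last line $F,G$ are the original functions.
\end{lemma}

\begin{proof}
For $j\geqslant1$ write $Z=Z_j(x)$ and $Z'=Z_{j-1}(x-u)$, and let $\E$ denote integration against $p_{t_{j-1}}(u)\,du$. Then $\E Z'=Z$.

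Consider $U$ and $V$ as functions on the cone. They are bounded, with bounded first and second derivatives, and supported where $\omega=1$. So their first order Taylor remainders from $Z$ to $Z'$ are $\lesssim\beta(Z,Z')$. The linear terms have mean zero, which proves \eqref{eq:s1}. The case $j=0$ is clear.

For \eqref{eq:s2}, put
\[ \Psi=\frac F{1+F}+\frac G{1+G}+\frac Y{1+Y},\qquad Y=G-\frac{|v|^2}{1+G}. \]
On the cone $Y$ is nonnegative and concave, so $0\leqslant\Psi\leqslant3$ and $\Psi$ is concave. On bounded subsets of the cone, minus its Hessian in a direction $(\dot F,\dot G,\dot v)$ is at least a constant times
\[ \dot F^2+\dot G^2+\Big|\dot v-\frac{v\dot G}{1+G}\Big|^2\gtrsim\dot F^2+\dot G^2+|\dot v|^2. \]
Use the integral form of Taylor's remainder, and keep the part of the segment $[Z,Z']$ within distance $1$ of an endpoint where $\omega\neq0$. This gives
\[ \beta(Z,Z')\lesssim\Psi(Z)+D\Psi(Z)(Z'-Z)-\Psi(Z'). \]
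Hence $e_i\lesssim\Psi(Z_i)-Q_{i-1}\Psi(Z_{i-1})$ for $i\geqslant1$. The sum in \eqref{eq:s2} now telescopes, apart from the term $e_0\leqslant1$.

For \eqref{eq:s3}, let $\mathfrak B=\{\frac18\leqslant F,G\leqslant5\}$. If $Z$ or $Z'$ lies in $\mathfrak B$, then $B(Z,Z')\gtrsim d^2/(1+d)$. Therefore
\begin{equation}\label{eq:b1}
\beta(Z,Z')\lesssim B(Z,Z')\big(1_{\mathfrak B}(Z)+1_{\mathfrak B}(Z')\big).
\end{equation}
Next, $\sqrt{e_j}$ is the $L^2(\E)$ norm of the pair
\[ \big(\omega(Z)\min(d,\sqrt d),\ \omega(Z')\min(d,\tfrac18)\big). \]
The squared $x$-gradient of the first entry is
\[ \lesssim1_{\mathfrak B}(Z)\Big((1+d)|\nabla Z|^2+\frac{|\nabla Z'|^2}{1+d}\Big). \]
That of the second is $\lesssim1_{\mathfrak B}(Z)|\nabla Z|^2+1_{\mathfrak B}(Z')|\nabla Z'|^2$. For $Z\in\mathfrak B$ we have $\E d\lesssim1$ and $1+d\gtrsim F'+G'$. So
\begin{equation}\label{eq:b2}
\begin{aligned}
|\nabla\sqrt{e_j}|^2\lesssim{}&1_{\mathfrak B}(Z)|\nabla Z|^2+\E\big[1_{\mathfrak B}(Z')|\nabla Z'|^2\big]\\
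&+1_{\mathfrak B}(Z)\,\E\Big[\frac{|\nabla F'|^2}{F'}+\frac{|\nabla G'|^2+|\nabla v'|^2}{G'}\Big].
\end{aligned}
\end{equation}

Undo the scaling, multiply by $2^{a+b}$ and sum over $a,b$. The rescaled boxes have bounded overlap. Thus \eqref{eq:b1} contributes $\lesssim B(Z,Z')$, and the first line of \eqref{eq:b2} contributes $\lesssim\fe(x,t_j)+\E\,\fe(x-u,t_{j-1})$. The second line contributes
\[ \lesssim G\,\E\frac{|\nabla F'|^2}{F'}+F\,\E\frac{|\nabla G'|^2+|\nabla v'|^2}{G'}. \]
By \eqref{eq:harnack}, $Q_{j-1}G_j\leqslant3G_{j-1}$ and $Q_{j-1}F_j\leqslant3F_{j-1}$. So the integral of the last expression is $\lesssim\int\fe(x,t_{j-1})\,dx$. The terms with $j=0$ contribute $\lesssim\int F_0G_0+t_0^2\int\fe(x,t_0)\,dx$.
\end{proof}

In view of \eqref{eq:cut} and \eqref{eq:s3}, the estimate \eqref{eq:goal} will follow once we show that
\begin{equation}\label{eq:piece}
\Big|\sum_{j=0}^J\langle S_jU_j,V_j\rangle\Big|\lesssim m.
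\end{equation}

\subsection{Passing to harmonic functions}
Put
\[ h_i=Q_iq(Q_i)^2\nu_i,\qquad H_j=\sum_{i\leqslant j}h_i, \]
and define $h_i',H_j'$ likewise from $\nu_i'$. Let
\[ \bH_j=\sum_{i\leqslant j}Q_ie_i,\qquad\bH=\bH_J. \]
By \eqref{eq:s1} and \eqref{eq:harnack},
\[ |h_i|+|h_i'|\lesssim Q_ie_i,\qquad|H_j|+|H_j'|\lesssim\bH_j. \]
Since $t_j+t_i\leqslant3(t_j-t_i)$ for $i<j$, the bounds \eqref{eq:harnack} and \eqref{eq:s2} give
\begin{equation}\label{eq:H1}
Q_j\bH_j\lesssim1.
\end{equation}
We also have
\begin{equation}\label{eq:H2}
\int\bH^r\lesssim m\qquad(r=1,2,8).
\end{equation}
To see this, run a Markov chain $X_J,\dots,X_0,X$. Let $X_J$ be distributed as Lebesgue measure, let the step from $X_i$ to $X_{i-1}$ have kernel $p_{t_{i-1}}$, and let the last step have kernel $p_{t_0}$. Then $X$ is distributed as Lebesgue measure, and $\bH(X)=\E[A\,|\,X]$ with $A=\sum_ie_i(X_i)$. By \eqref{eq:s2}, $\E[\sum_{i\leqslant j}e_i(X_i)\,|\,X_j]\leqslant C$ for all $j$. The energy inequality for increasing processes \cite{DM}, which follows by expanding the power and conditioning successively, gives
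\[ \E A^r\leqslant r!\,C^{r-1}\E A\lesssim m. \]
Jensen's inequality proves \eqref{eq:H2}.

By \eqref{eq:duhamel},
\[ U_j-Q_jH_j=\sum_{i\leqslant j}P_{t_j-t_i}(I-\Pi_i^2)\nu_i,\qquad I-\Pi_i^2=(I-Q_i)^4(I+\Pi_i). \]
The same formula holds for $V_j-Q_jH_j'$, with $\nu_i'$ in place of $\nu_i$. Hence, by \eqref{eq:analytic} and \eqref{eq:s1}, there are probability measures $\lambda_{ij}$ such that
\[ |U_j-Q_jH_j|+|V_j-Q_jH_j'|\lesssim\sum_{i\leqslant j}16^{i-j}\,\lambda_{ij}*e_i. \]
By \eqref{eq:R2} and \eqref{eq:fisher},
\[ \int|S_j|(\lambda_{ij}*e_i)\lesssim\int e_i+t_j^2\int|\nabla\sqrt{e_i}|^2\leqslant4^{j-i}D_i. \]
The functions $V_j$ and $S_jQ_jH_j$ are $\lesssim1$, the second by \eqref{eq:H1} and \eqref{eq:R1}. Therefore
\[ |\langle S_j(U_j-Q_jH_j),V_j\rangle|+|\langle S_jQ_jH_j,V_j-Q_jH_j'\rangle|\lesssim\sum_{i\leqslant j}4^{i-j}D_i. \]
Summing over $j$, we obtain
\[ \sum_j\langle S_jU_j,V_j\rangle=\sum_j\langle\cT_jH_j,H_j'\rangle+O(m). \]

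\subsection{Use of the $L^2$ bound}
Summation by parts gives
\begin{equation}\label{eq:abel}
\begin{aligned}
\sum_{j=0}^J\langle\cT_jH_j,H_j'\rangle={}&\langle\cT_{<J+1}H_J,H_J'\rangle\\
&-\sum_{i=1}^J\big(\langle\cT_{<i}h_i,H_i'\rangle+\langle\cT_{<i}H_{i-1},h_i'\rangle\big).
\end{aligned}
\end{equation}
The first term on the right is $\lesssim m$, by Lemma~\ref{lem:fact} and \eqref{eq:H2}.

Let $\bM=\sup_t(P_t\bH^4)^{1/4}$, so that $\bM\geqslant\bH$ almost everywhere. Fix $i\geqslant1$ and put $\alpha=(Q_ie_i)^{1/2}$. If $e_i=0$ almost everywhere, the $i$-th term in \eqref{eq:abel} vanishes. Otherwise $\alpha>0$. We claim that
\begin{equation}\label{eq:local}
|\langle\cT_{<i}h_i,H_i'\rangle|+|\langle\cT_{<i}H_{i-1},h_i'\rangle|\lesssim D_i+\|\alpha\bM\|_2^2.
\end{equation}

We move one factor $\alpha$ across the operator. Since $|h_i|+|h_i'|\lesssim\alpha^2$, Lemma~\ref{lem:fact} gives
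\[ |\langle\cT_{<i}(h_i/\alpha),\alpha H_i'\rangle|+|\langle\cT_{<i}(\alpha H_{i-1}),h_i'/\alpha\rangle|\lesssim\|\alpha\|_2\|\alpha\bM\|_2, \]
and $\|\alpha\|_2^2\leqslant D_i$. It remains to estimate the two commutators at each scale $j<i$. Put
\begin{align*}
O_j(x)&=\int p_{2t_j}(u)|\alpha(x+u)-\alpha(x)|^2du,\\
\delta_j(x)&=\int p_{2t_j}(u)|\sqrt{e_i}(x+u)-\sqrt{e_i}(x)|^2du+t_j^2|\nabla\sqrt{e_i}(x)|^2.
\end{align*}
Minkowski's inequality and \eqref{eq:fisher} give $O_j+t_j^2|\nabla\alpha|^2\leqslant Q_i\delta_j$. For $\varphi=\sqrt{e_i}$ we have
\[ \iint\gamma_s(u)|\varphi(x+u)-\varphi(x)|^2du\,dx\leqslant\min\big(4\|\varphi\|_2^2,s\|\nabla\varphi\|_2^2\big)\lesssim(s/t_i^2)^{1/4}D_i. \]
Since $\int s^{1/4}\mu_{2t_j}(ds)\lesssim t_j^{1/2}$, it follows that
\begin{equation}\label{eq:delta}
\int O_j\leqslant\int\delta_j\lesssim2^{(j-i)/2}D_i.
\end{equation}

The first commutator is
\[ \iint\langle\cT_j(x,y),H_i'(x)\rangle\,h_i(y)\Big(1-\frac{\alpha(x)}{\alpha(y)}\Big)dy\,dx. \]
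We have
\[ \Big|h_i(y)\Big(1-\frac{\alpha(x)}{\alpha(y)}\Big)\Big|\lesssim\alpha(x)|\alpha(y)-\alpha(x)|+|\alpha(y)-\alpha(x)|^2. \]
Apply \eqref{eq:R1} to the first summand and \eqref{eq:R2} to the second. The commutator is
\[ \lesssim\int\bH_i\,\alpha\,O_j^{1/2}+\int\bH_i\,(Q_i\delta_j+P_{2t_j}Q_i\delta_j)\lesssim\int\alpha\bM\,O_j^{1/2}+\int\delta_j, \]
where the last step uses \eqref{eq:H1}.

The second commutator is
\[ \iint\langle\cT_j(x,y),h_i'(x)\rangle\,H_{i-1}(y)\Big(1-\frac{\alpha(y)}{\alpha(x)}\Big)dy\,dx. \]
By \eqref{eq:R1}, and H\"older's inequality with exponents $\frac32$ and $3$, it is
\[ \lesssim\int\alpha\,O_j^{1/2}(P_{2t_j}\bH^4)^{1/4}\leqslant\int\alpha\bM\,O_j^{1/2}. \]

By \eqref{eq:delta}, both commutators are $\lesssim2^{(j-i)/4}(D_i+\|\alpha\bM\|_2^2)$. Summing over $j<i$ proves \eqref{eq:local}.

The sum of \eqref{eq:local} over $i$ is $\lesssim m+\int\bH\bM^2$. By Stein's maximal theorem \cite{St70}, $\sup_tP_t$ is bounded on $L^2$ with an absolute constant. Using this and \eqref{eq:H2},
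\[ \int\bH\bM^2\leqslant\int\bH+\|\bH\|_2\|\bM^4\|_2\lesssim m+\|\bH\|_2\|\bH^4\|_2\lesssim m. \]
This proves \eqref{eq:piece}, and hence \eqref{eq:goal}.

\subsection{Comparison of the energies}
It remains to prove \eqref{eq:avg}. Averaged over $\vartheta$, the terms $t_j^2\int\fe(x,t_j)\,dx$ add up to exactly $\iint\fe\,t\,dx\,dt$.

For the other terms, fix $x$ and $t$. Let $Z^\circ=Z(x,2t)$ and $b(y,s)=B(Z^\circ,Z(y,s))$. Then $b\geqslant0$ and $b(x,2t)=0$. Where $|z|\lesssim\ell$, the function $(z,\ell)\mapsto|z|^2/\ell$ has bounded gradient and Hessian $\lesssim1/\ell$. As $Z$ is harmonic, it follows that
\[ |\Delta b|\lesssim(G+G^\circ)\frac{|\nabla F|^2}F+(F+F^\circ)\frac{|\nabla G|^2+|\nabla v|^2}G. \]
Here the mixed terms, of size $|\nabla F|(|\nabla G|+|\nabla v|)$, have been absorbed by the Cauchy--Schwarz inequality.

The Green function of the half-space $\{s>t\}$ with pole at $(x,2t)$ is
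\[ \mathcal G_x(y,s)=\frac12\int_{|s-2t|}^sp_r(x-y)\,dr. \]
It\^o's formula and Fatou's lemma give
\[ \int p_t(x-y)\,b(y,t)\,dy\leqslant\int_t^\infty\!\!\int\mathcal G_x|\Delta b|\,dy\,ds. \]
Now integrate in $x$. We have $\int\mathcal G_x\,dx\leqslant t$. In the range of integration $s\leqslant r+2t\leqslant3s$, so \eqref{eq:harnack} gives
\[ \int\mathcal G_x(y,s)\,G(x,2t)\,dx\leqslant3t\,G(y,s), \]
and the same for $F$. Therefore
\[ \iint p_t(x-y)B(Z(x,2t),Z(y,t))\,dx\,dy\lesssim t\int_t^\infty\!\!\int\fe(y,s)\,dy\,ds. \]
Take $t=t_j$ and use $\sum_{t_j<s}t_j\leqslant2s$. This proves \eqref{eq:avg} and Proposition~\ref{prop}.

\section{Kernels with One Derivative}

In this section we prove Theorem~\ref{thm:ex}. Let $\Lambda=(\log n)^2$. Fix a smooth function $0\leqslant\varphi\leqslant1$, equal to $1$ on $[0,1]$ and supported in $[-1,2]$. Put
\[ a(x)=\sum_{l\in\mathbb Z}\varphi(x_1-l\Lambda),\qquad\kappa=\int_{\Lambda^2}^{\sqrt n}\gamma_s\,\frac{ds}s,\qquad Tf=a\cdot(\kappa*f). \]
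For large $n$, the mass $N=\int\kappa$ is comparable to $\log n$.

By \eqref{eq:chi} and Markov's inequality,
\[ \kappa(z)\leqslant2k(z)\min(1,n^{3/2}/|z|^2)\leqslant2k(z)\min(1,n/|z|). \]
The same substitution gives
\[ |\nabla\kappa(z)|\leqslant\int_0^\infty\frac{|z|}s\,\gamma_s(z)\,\frac{ds}s=\frac{2nk(z)}{|z|}. \]
Since $|\nabla a|\lesssim1$, the kernel $a(x)\kappa(x-y)$ satisfies the stated estimates.

For $s\geqslant\Lambda^2$ we have $\gamma_s*a^2\lesssim1/\Lambda$, and hence
\[ \|a\,(\gamma_s*f)\|_2^2\leqslant\int f^2\,(\gamma_s*a^2)\lesssim\|f\|_2^2/\Lambda. \]
Thus $\|T\|_{L^2\to L^2}\lesssim N/\sqrt\Lambda\lesssim1$. Testing on indicator functions of cubes whose side length tends to infinity gives
\[ \|T\|_{L^p\to L^p}\geqslant N\Lambda^{-1/p}\gtrsim(\log n)^{1-2/p}. \]

\end{document}
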